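# Exponential mixing for Viana maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the SRB measure of a Viana map has exponential decay of correlations for Hölder observables, up to its period. The best previous bound was $e^{-c\sqrt n}$. The result holds for every parameter of the quadratic skew product with nonzero coupling and a trapping annulus, and for all nearby maps. We also show that for some Viana maps the rate $e^{-c\sqrt n}$ is optimal when one observable is merely bounded. These maps mix exponentially but have no Young tower with exponential tails. The proof resembles the escape-time scheme of Díaz-Ordaz, Holland and Luzzatto, with frequencies in place of intervals.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$, let $d\ge16$ be an integer, and put
$$F_{a,\alpha}(\theta,x)=(d\theta,\ a+\alpha\sin2\pi\theta-x^2).$$
Choose $a_0\in(1,2)$ such that $0$ is strictly preperiodic for $x\mapsto a_0-x^2$. For small $\alpha>0$ there is a compact interval $I\subset(-2,2)$ such that $F_{a_0,\alpha}$ maps $M=\mathbb T\times I$ into its interior. A *Viana map* is a map in a small $C^3$ neighbourhood of such an $F_{a_0,\alpha}$.

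The *basin* of an invariant probability measure is the set of points whose empirical measures converge to it. The measure is *physical* if its basin has positive area.

### Previous results

Viana [V] proved that these maps have two positive Lyapunov exponents almost everywhere. By Alves [A] and Alves–Viana [AV], they have a unique absolutely continuous invariant probability measure, the SRB measure, and its basin has full area. If the quadratic map is renormalizable, mixing statements must be read for an iterate.

Alves, Luzzatto and Pinheiro [ALP] proved superpolynomial decay of correlations. Baladi and Gouëzel [BG] and Gouëzel [G] obtained $O(e^{-c\sqrt n})$ for Hölder against bounded observables. To my knowledge this is still the best bound, even for two smooth observables. The possibility of a faster rate is raised in Luzzatto's 2003 survey [Lu, §6]. The known large deviation bounds are also stretched exponential [AFLV, AF].

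Exponential mixing is known in neighbouring settings:

- for the measure of maximal entropy of Viana maps (Delplanque–Li [DL]);
- for Viana-like maps whose fibres contract on average (Alves–Bahsoun [AB]);
- for classes of partially hyperbolic maps without critical points (Castorrini–Liverani [CL]).

Allowing critical points, Tsujii [T1] proved that generic $C^{19}$ partially hyperbolic surface endomorphisms have finitely many physical measures, without a mixing rate.

### New results

**Theorem A.** *Let $d\ge16$, $a\in\mathbb R$ and $\alpha\ne0$. Let $I\subset[-2,2]$ be a compact interval such that $F_{a,\alpha}$ maps $M=\mathbb T\times I$ into its interior. Every $C^3$ map $F$ sufficiently $C^2$-close to $F_{a,\alpha}$ has the following properties.*

1. *$F$ has finitely many physical measures. They are ergodic, and their basins cover almost all of $M$.*
2. *Each physical measure $\mu$ is the average of $q\ge1$ mutually singular probability measures cyclically permuted by $F$, its cyclic components. For each cyclic component $\nu$ and each $\gamma\in(0,1]$ there are $C>0$ and $\tau<1$ such that*
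$$\Big|\int\psi\cdot\phi\circ F^{qn}\,d\nu-\int\psi\,d\nu\int\phi\,d\nu\Big|\le C\tau^n\|\psi\|_{C^\gamma}\|\phi\|_{C^\gamma}.$$
*If $\mu$ is mixing, then $q=1$.*
3. *If there is only one physical measure $\mu$, then for every continuous $\phi$ and every $\varepsilon>0$, the measure $\mu\{|\frac1n\sum_{k<n}\phi\circ F^k-\mu(\phi)|>\varepsilon\}$ decays exponentially in $n$.*

This applies to every Viana map. It requires no condition on the critical orbit and no smallness of $\alpha$. It does not cover the extension of Viana's construction to $2\le d\le15$ in [BST].

**Theorem B.** *For each $d\ge16$ and each $a_0$ as above, there are arbitrarily small $\alpha>0$ such that $F=F_{a_0,\alpha}$ and its SRB measure $\mu$ have the following property. There are a smooth function $\psi$, with mean zero for every cyclic component, compact sets $A_n$ and a constant $C$ such that*
$$\int\psi\cdot\mathbf 1_{A_n}\circ F^n\,d\mu\ge e^{-C\sqrt n}\qquad\text{for all large }n.$$

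Thus the exponent $\sqrt n$ in Gouëzel's theorem is optimal for bounded observables. A Young tower with exponential tails, of the kind constructed in [DHL], gives exponential decay against bounded observables [Y]. So these maps have no such tower.

Theorem A follows from a general criterion. Write $\mathcal C_\kappa=\{v\in\mathbb R^2:|v_2|\le\kappa|v_1|\}$. A point is *regular* if $\det DF\ne0$ there.

**Theorem C.** *Let $I$ be a compact interval, $M=\mathbb T\times I$, and let $F:M\to\operatorname{int}M$ be $C^3$. Conclusions 1–3 of Theorem A hold under the following assumptions.*

- **(H1)** *There are $0<\kappa'<\kappa$ and $\Lambda>1$ such that $DF(y)v\in\mathcal C_{\kappa'}$ and $|(DF(y)v)_1|\ge\Lambda|v_1|$ for all $y\in M$ and $v\in\mathcal C_\kappa$.*
- **(H2)** *Almost every point is regular, and each point has at most $m_0<\infty$ regular preimages.*
- **(H3)** *There is an integer $m<\Lambda$ such that, for each point $z$ and each vector $v\ne0$, at most $m$ regular preimages $y$ of $z$ satisfy $v\in DF(y)\mathcal C_\kappa$.*

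### The method

Díaz-Ordaz, Holland and Luzzatto [DHL] treat interval maps with critical points and singularities as follows. They chop an interval into pieces indexed by depth, iterate the pieces separately, and chop again. A piece is stopped when it *escapes* to large scale. Weighing the number of itineraries against their size shows that the unescaped part is exponentially small.

Applied to subsets of phase space, this scheme produces an exponential tower, which Theorem B rules out. Our argument resembles this scheme but chops the observable instead. Pieces are dyadic frequency blocks, depth is the logarithm of the frequency, and large scale is a finite-dimensional space of low frequencies. A passage near the critical line shrinks a set and delays its escape. The same passage lowers the frequency of a pulled-back function, and so helps it escape. This gain outweighs the vanishing Jacobian once size is measured with more than half a derivative in $L^2$.

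The conical frequency decomposition and Lemma 1 follow Baladi–Tsujii [BT]. Counting non-transversal preimages to obtain $L^2$ cancellation is Tsujii's idea [T1, T2]. Section 6 uses a version of Viana's admissible curves [V].

## 2. Pieces

Sections 2–4 prove Theorem C. Rescale $x$ so that $I\subset(0,1)$, and regard $M$ as a subset of $\mathbb T^2$. Fix a smooth $\chi:\mathbb T^2\to[0,1]$ supported in $\operatorname{int}M$ and equal to $1$ on $F(M)$. Put $L=\sup\|DF\|>1$, and fix
$$s\in(\tfrac12,1)\quad\text{with}\quad mL^{2s-1}<\Lambda. \tag{1}$$

Choose $\kappa'<\kappa_1<\kappa_2<\kappa$, and set
$$\Omega^v=\{\tfrac12\le|\xi|\le2,\ |\xi_1|\le\kappa_2|\xi_2|\},\qquad \Omega^h=\{\tfrac12\le|\xi|\le2,\ |\xi_1|\ge\kappa_1|\xi_2|\}.$$
Take a smooth $\beta_0$ equal to $1$ on $\{|\xi|\le1\}$ and supported in $\{|\xi|\le2\}$. Write $\beta_0(\xi)-\beta_0(2\xi)=\beta^v(\xi)+\beta^h(\xi)$, with $\beta^v,\beta^h$ smooth and supported in $\Omega^v,\Omega^h$ respectively. The Fourier multipliers
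$$\Delta_0=\beta_0(D),\qquad\Delta_r^v=\beta^v(2^{-r}D),\qquad\Delta_r^h=\beta^h(2^{-r}D)\qquad(r\ge1)$$
sum to the identity and are uniformly bounded on every $L^p$.

Let $\mathcal B$ be the Banach space of distributions on $\mathbb T^2$ for which
$$\|\phi\|=\|\Delta_0\phi\|_\infty+\sum_{r\ge1}\Big(2^{sr}\|\Delta^v_r\phi\|_2+2^{-r/2}\|\Delta^h_r\phi\|_\infty\Big)<\infty.$$
Fourier coefficients are continuous functionals on $\mathcal B$. Since $s<1$, the space $C^1$ embeds continuously in $\mathcal B$. It is dense because $\beta_0(2^{-r}D)\phi\to\phi$ in $\mathcal B$.

A *vertical piece of depth $r$* is a trigonometric polynomial $u$ with frequencies in $2^r\Omega^v$. Its *size* is $[u]=2^{sr}\|u\|_2$. A *horizontal piece* has frequencies in $2^r\Omega^h$ and size $[u]=2^{-r/2}\|u\|_\infty$. In both cases $\|u\|_\infty\le C2^r\|u\|_2$.

In Sections 2 and 3 we write $G=F^n=(G_1,G_2)$. A *weight* is a $C^2$ function $\rho$ supported in $\operatorname{supp}\chi$. Constants $C_n$ may depend on $n$. Unless stated otherwise, $C$ and $c$ do not. None of them depends on the pieces or their depths.

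**Lemma 1.** *Fix $n$, a function $\sigma\in C_c^\infty(\mathbb R^2)$, a compact set $\Omega\subset\mathbb R^2$ and $\varepsilon>0$. Let $j,r\ge0$ and $N=2^{\max(j,r)}$, and let $\rho$ be a weight. Suppose that $u$ has frequencies in $2^r\Omega$ and that*
$$|DG(y)^T\xi-\eta|\ge\varepsilon N\qquad(y\in\operatorname{supp}\rho,\ \xi\in2^r\Omega,\ \eta\in2^j\operatorname{supp}\sigma).$$
*Then, with $C'$ depending only on the fixed data,*
$$\|\sigma(2^{-j}D)(\rho\cdot u\circ G)\|_\infty\le C'N^{-2}\|\rho\|_{C^2}\|u\|_\infty.$$

*Proof.* Choose $\tilde\sigma\in C_c^\infty$ equal to $1$ on $\Omega$, with support so close to $\Omega$ that the hypothesis persists with $\varepsilon/2$. Then $u=\tilde\sigma(2^{-r}D)u$. Lift to $\mathbb R^2$, and write $\rho=\sum_{e\in\mathbb Z^2}\rho_e$ using a partition of unity by translates of one bump function. The contribution of $\rho_e$ is an integral operator in $u$ with kernel
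$$K_e(z,z')=\iiint e^{2\pi i(\eta\cdot(z-y)+\xi\cdot(G(y)-z'))}\sigma(2^{-j}\eta)\,\tilde\sigma(2^{-r}\xi)\,\rho_e(y)\,dy\,d\eta\,d\xi.$$

Put $w=DG(y)^T\xi-\eta$, and integrate by parts twice in $y$ using $(2\pi i|w|^2)^{-1}w\cdot\nabla_y$. This uses three derivatives of $G$. It replaces $\rho_e$ by an amplitude whose derivatives of order $l$ in $(\eta,\xi)$ are $O(N^{-2-l}\|\rho\|_{C^2})$. Integrating by parts in $\eta$ and $\xi$ then gives
$$|K_e(z,z')|\le C'N^{-2}\|\rho\|_{C^2}\int_{\operatorname{supp}\rho_e}k_j(z-y)\,k_r(G(y)-z')\,dy,$$
where $k_j(z)=4^j(1+2^j|z|)^{-3}$. Integrate in $z'$, sum over $e$, and integrate in $y$. No invertibility of $G$ is needed. ∎

By (H1), $|\partial_\theta G_1+t\,\partial_xG_1|\ge\Lambda^n$ for $|t|\le\kappa$. Hence $|\partial_\theta G_1|\ge\Lambda^n+\kappa|\partial_xG_1|$. Put
$$b=-\frac{\partial_xG_1}{\partial_\theta G_1},\qquad V=b\,\partial_\theta+\partial_x,\qquad\lambda=\frac{\det DG}{\partial_\theta G_1}.$$
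Cut $b$ off outside $\operatorname{supp}\chi$, so that it is a $C^2$ function on $\mathbb T^2$ with $|b|\le1/\kappa$. The chain rule, the area formula and (H2) give
$$V(u\circ G)=\lambda\cdot(\partial_xu)\circ G\ \text{ on }\operatorname{supp}\chi,\qquad\int_M|\lambda|\,f\circ G\le m_0^n\int f\quad(f\ge0). \tag{2}$$

**Lemma 2.** *For $g\in C^1(\mathbb T^2)$ and $j\ge1$,*
$$\|\Delta_j^vg\|_2\le C_n2^{-j}\big(\|Vg\|_2+\|g\|_2\big), \tag{3}$$
$$\|\Delta_j^vg\|_2^2\le C_n2^{-j}\big(\|g\,Vg\|_1+\|g\|_2^2\big). \tag{4}$$

*Proof.* For $f=\Delta^v_jg$, Plancherel's theorem gives $\|\partial_\theta f\|_2\le\kappa_2\|\partial_xf\|_2$. Therefore
$$\|Vf\|_2\ge(1-\kappa_2/\kappa)\|\partial_xf\|_2\ge c2^j\|f\|_2.$$
If $K_j$ is the convolution kernel of $\Delta_j^v$, then the commutator $[V,\Delta_j^v]$ has kernel
$$\partial_\theta K_j(z-y)(b(z)-b(y))+K_j(z-y)\partial_\theta b(y).$$
By Schur's test it is bounded on $L^2$ uniformly in $j$. This proves (3).

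Real numbers satisfy $(A-B)^2\le2\big|A|A|-B|B|\big|$. Applying this to real and imaginary parts, every $C^1$ function $f$ of one variable satisfies $|f(t)-f(0)|^2\le4\int_0^t|ff'|$. Let $\Phi_t$ be the flow of $V$. Its Jacobian is bounded above and below for $0\le t\le1$, so
$$\|g\circ\Phi_t-g\|_2^2\le C_nt\,\|g\,Vg\|_1.$$
Put $g_1=2^j\int_0^{2^{-j}}g\circ\Phi_t\,dt$, so that $Vg_1=2^j(g\circ\Phi_{2^{-j}}-g)$. Both $\|g-g_1\|_2^2$ and $4^{-j}\|Vg_1\|_2^2$ are at most $C_n2^{-j}\|g\,Vg\|_1$. Applying (3) to $g_1$ proves (4). ∎

The next lemma controls all passages near the critical set.

**Lemma 3.** *Let $u$ be a vertical piece of depth $r$, let $\rho$ be a weight with $\|\rho\|_{C^2}\le1$, and put $g=\rho\cdot u\circ G$. For all $j\ge1$,*
$$\|g\|_2+\|\Delta_0g\|_\infty+2^{-j/2}\|\Delta_j^hg\|_\infty\le C_n2^{r/2}\|u\|_2, \tag{5}$$
$$\|\Delta_j^vg\|_2\le C_n2^{(r-j)/2}\|u\|_2. \tag{6}$$

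*Proof.* Let $W(\theta)=\max_x|u(\theta,x)|^2$. Then
$$\int W\le\|u\|_2^2+2\|u\|_2\|\partial_xu\|_2\le C2^r\|u\|_2^2.$$
For fixed $x\in I$, the map $G_1(\cdot,x)$ is a covering of the circle, and its derivative has modulus between $1$ and $L^n$. Hence
$$\sup_x\int|g(\theta,x)|^2\,d\theta\le C_n2^r\|u\|_2^2.$$
This bounds the first two terms of (5). The kernel of $\Delta_j^h$ is bounded by $C4^j(1+2^j|\theta|)^{-2}(1+2^j|x|)^{-2}$. Cauchy–Schwarz therefore gives $\|\Delta^h_jg\|_\infty^2\le C2^j\sup_x\int|g|^2d\theta$, which completes (5).

By (2) and (5),
$$\|g\,Vg\|_1\le C_n\Big(\int_M|u\circ G|^2+\|u\,\partial_xu\|_1\Big)\le C_n2^r\|u\|_2^2,$$
where the integral over $M$ is bounded using $W$ as above. Now (6) follows from (4). ∎

## 3. Escape to large scale

We first weigh the number of contributing itineraries, at most $m^n$, against their size, of order $\Lambda^{-n}$.

**Lemma 4.** *There is $C$, independent of $n$ and $k\in\mathbb Z$, such that every vertical piece $u$ of depth $r\ge r(n,k)$ satisfies*
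$$\|\Delta^v_{r+k}(\chi\cdot u\circ G)\|_2^2\le C2^{-k}(m/\Lambda)^n\|u\|_2^2.$$

*Proof.* Fix $n$ and $k$. Put $j=r+k$ and
$$Q=16\sqrt{1+\kappa^2}\;2^{-k}(m/\Lambda)^n.$$
In this proof, $o(1)$ and $O(\cdot)$ refer to $r\to\infty$ with all other choices fixed, uniformly in $u$.

Let $\Omega^+=\{\frac14<|\xi|<4,\ |\xi_1|<\kappa|\xi_2|\}$. Choose $\varepsilon>0$ such that the closed $4\varepsilon$-neighbourhood of $\Omega^v$ lies in $\Omega^+$. Choose a smooth $\omega:\mathbb R^2\to[0,1]$ equal to $1$ on the $2\varepsilon$-neighbourhood of $\Omega^v$ and supported in its $3\varepsilon$-neighbourhood.

Given $\delta>0$, write $\chi=\rho_0+\dots+\rho_N$ with smooth $\rho_i\ge0$ such that:

- $|\lambda|\le\delta$ on $\operatorname{supp}\rho_0$;
- for $i\ge1$, $\rho_i$ is supported in a disc $B_i$ with centre $y_i$, on which $G$ is a diffeomorphism onto its image and $\|DG-DG(y_i)\|\le2^{k-2}\varepsilon$.

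*Step 1: the critical part.* By (2), (3) and the bound $\int_M|u\circ G|^2\le C_n2^r\|u\|_2^2$,
$$\|\Delta_j^v(\rho_0\cdot u\circ G)\|_2^2\le\big(C_n4^{-k}\delta+o(1)\big)\|u\|_2^2,$$
with $C_n$ independent of $\delta$. Fix $\delta$ so that $C_n4^{-k}\delta\le Q$.

*Step 2: selecting frequencies.* For $i\ge1$ put
$$\pi_i(\xi)=\omega(\xi)\,\omega(2^{-k}DG(y_i)^T\xi),\qquad u_i=\pi_i(2^{-r}D)u.$$
The frequencies of $u-u_i$ lie in $2^r\Omega_i$, where
$$\Omega_i=\{\xi\in\Omega^v:\operatorname{dist}(2^{-k}DG(y_i)^T\xi,\Omega^v)\ge2\varepsilon\}.$$
This distance remains at least $\varepsilon$ when $y_i$ is replaced by any $y\in B_i$. Lemma 1 gives
$$\|\Delta_j^v(\rho_i\cdot(u-u_i)\circ G)\|_\infty=O(4^{-r})\|u-u_i\|_\infty=o(1)\|u\|_2.$$
Since $\sum\rho_i\le1$, the remaining terms satisfy
$$\Big\|\sum_{i\ge1}\rho_i\cdot u_i\circ G\Big\|_2^2\le\sum_{i\ge1}\int W_i|u_i|^2,\qquad W_i=\frac{\rho_i}{|\det DG|}\circ(G|_{B_i})^{-1}. \tag{7}$$
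Each $W_i$, extended by zero, is continuous on $\mathbb T^2$.

*Step 3: number against size.* We claim that
$$\sum_{i\ge1}W_i(z)\pi_i(\xi)^2\le Q\qquad\text{for all }z,\xi. \tag{8}$$
We may assume $\xi\in\Omega^+$. The left side is at most $\sum_y|\det DG(y)|^{-1}$, summed over the regular preimages $y$ of $z$ under $G$ for which $\eta=DG(y)^T\xi$ lies in $2^k\Omega^+$.

For such $y$, the vector $v=(1,-\eta_1/\eta_2)$ lies in $\mathcal C_\kappa$, and $w=DG(y)v$ is orthogonal to $\xi$. So $DG(y)\mathcal C_\kappa$ contains the fixed line $\xi^\perp$. Pulling this line back one step at a time and using (H3), we see that there are at most $m^n$ such points $y$.

Put $w'=DG(y)(0,1)$. Since $\xi\cdot w=0$ and $\xi\cdot w'=\eta_2$,
$$|\det DG(y)|=|\det(w,w')|=|w_1|\frac{|\eta_2|}{|\xi_2|}\ge\frac{\Lambda^n2^k}{16\sqrt{1+\kappa^2}}.$$
This proves (8).

*Step 4: summation.* Choose finitely many smooth real functions $\zeta_l$ with $\sum\zeta_l^2=1$, and points $z_l$, such that $W_i\le W_i(z_l)+Q/N$ on $\operatorname{supp}\zeta_l$ for all $i$. The commutator of $\zeta_l$ with $\pi_i(2^{-r}D)$ has norm $O(2^{-r})$ on $L^2$, by Schur's test. By Plancherel's theorem and (8),
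$$\sum_i\int W_i|u_i|^2\le\sum_{i,l}W_i(z_l)\|\pi_i(2^{-r}D)(\zeta_lu)\|_2^2+(Q+o(1))\|u\|_2^2\le(2Q+o(1))\|u\|_2^2.$$
Together with Steps 1 and 2, this proves the lemma. ∎

**Proposition 5 (escape estimate).**

(a) *For every $n\ge1$, every weight $\rho$ and every piece $u$, we have $\|\rho\cdot u\circ F^n\|\le C_n\|\rho\|_{C^2}[u]$.*

(b) *There are $n$ and $r_0$ such that $\|\chi\cdot u\circ F^n\|\le\frac12[u]$ for every piece $u$ of depth greater than $r_0$.*

*Proof.* Let $u$ have depth $r$ and put $g=\rho\cdot u\circ G$. We chop $g$ into its blocks, of depths $j$, and add their sizes. Factors $\|\rho\|_{C^2}$ are suppressed.

*Horizontal pieces.* Let $\xi\in2^r\Omega^h$, and let $v\in\mathcal C_\kappa$ with $v_1=1$. By (H1),
$$|DG^T\xi\cdot v|\ge\Lambda^n(|\xi_1|-\kappa'|\xi_2|)\ge c_1\Lambda^n2^r, \tag{9}$$
with $c_1>0$ independent of $n$. Every $\eta\in2^j\Omega^v$ is orthogonal to such a $v$. Thus $|DG^T\xi-\eta|$ is at least $c2^r$. It is also at least $2^{j-1}-L^n2^{r+1}$. So Lemma 1 applies to every $\Delta_j^vg$, with $\varepsilon$ depending only on $n$.

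Taking $v=(1,0)$ in (9), we see that Lemma 1 also applies to $\Delta_j^hg$, and to $\Delta_0g$ when $j=0$, provided $2^j\le c_1\Lambda^n2^{r-2}$. For the other values of $j$ we use the trivial bound $C\|u\|_\infty$. Hence
$$\|g\|\le\Big(C_n\sum_j2^{sj}4^{-\max(j,r)}+C\Lambda^{-n/2}2^{-r/2}\Big)\|u\|_\infty\le\big(C_n2^{-r/2}+C\Lambda^{-n/2}\big)[u]. \tag{10}$$

*Vertical pieces.* Here $\|u\|_\infty\le C2^{(1-s)r}[u]$. There are three groups of blocks.

- For $\Delta_0g$ and $\Delta_j^hg$, use (5) when $j\le r$ and the trivial bound when $j>r$. Their total size is at most $C_n\,r\,2^{-(s-1/2)r}[u]$.
- For $\Delta^v_{r+k}g$ with $2^k\ge8L^n$, Lemma 1 applies with $\varepsilon=1/4$. Their total size is at most $C_n2^{-r}[u]$.
- For $\Delta^v_{r+k}g$ with $2^k<8L^n$, (6) bounds the size by $C_n2^{(s-1/2)k}[u]$. This is summable as $k\to-\infty$, because $s>1/2$.

This proves (a).

Now take $\rho=\chi$ and let $r\to\infty$. The first two groups are $o(1)[u]$. For the third, Lemma 4 and dominated convergence give
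$$\limsup_{r\to\infty}\ \sup_u\frac{\|g\|}{[u]}\le C(m/\Lambda)^{n/2}\sum_{2^k<8L^n}2^{(s-1/2)k}\le C\big(mL^{2s-1}/\Lambda\big)^{n/2}.$$
By (1) and (10), we obtain (b) by choosing first $n$ and then $r_0$ large. ∎

For $\psi\in C^2(\mathbb T^2)$ define $U_\psi\phi=\chi\psi\cdot\phi\circ F$, and put $U=U_1$. By (a), and since $\Delta_0$ has finite rank, $U_\psi$ extends from $C^1$ to $\mathcal B$ with $\|U_\psi\|\le C\|\psi\|_{C^2}$. Because $\chi=1$ on $F(M)$, we have $U^k\phi=\chi\cdot\phi\circ F^k$ for $\phi\in C^1$ and $k\ge1$.

Take $n$ and $r_0$ from (b). Let $P=\beta_0(2^{-r_0}D)$ select the large-scale part, and put $R=U^n(1-P)$. Then (b) gives
$$U^{nk}=R^k+\sum_{i<k}U^{n(k-i)}PR^i,\qquad\|R^k\|\le2^{-k}.$$
Here $PR^i\phi$ is the part of $\phi$ that escapes at step $i$, and $R^k\phi$ is the part that has not escaped. This is the analogue of [DHL, Proposition 1]. Since $U^n-R$ has finite rank, **the essential spectral radius of $U$ on $\mathcal B$ is less than $1$.**

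## 4. Proof of Theorem C

### The peripheral spectrum

Let $\Pi$ be the spectral projection of $U$ for its spectrum in $\{|\zeta|\ge1\}$. Its range $E$ is finite-dimensional, and $\|U^k(1-\Pi)\|\le C\tau^k$ for some $\tau<1$. By density, $\Pi(C^1)=E$.

For $\phi\in C^1$ we have $\|U^k\phi\|_\infty\le\|\phi\|_\infty$. So the Fourier coefficients of $U^k\Pi\phi$ stay bounded, and $U|_E$ has bounded powers. It is therefore diagonalizable, with eigenvalues in a finite subset $Z$ of the unit circle:
$$U^k=\sum_{\zeta\in Z}\zeta^k\Pi_\zeta+O(\tau^k),\qquad\operatorname{rank}\Pi_\zeta<\infty. \tag{11}$$

Call a probability measure $\nu$ on $F(M)$ *tame* if $|\nu(\phi)|\le C\|\phi\|$ for $\phi\in C^1$. For tame $\nu$ and $k\ge1$,
$$\int\psi\cdot\phi\circ F^k\,d\nu=\nu(U_\psi U^{k-1}\phi)=\sum_{\zeta\in Z}\zeta^kB^\nu_\zeta(\psi,\phi)+O\big(\tau^k\|\psi\|_{C^2}\|\phi\|_{C^1}\big), \tag{12}$$
where the $B^\nu_\zeta$ are bilinear forms of finite rank.

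Let $\ell=\chi\,dz/\int\chi$. By (11), the averages $\frac1K\sum_{k<K}F^k_*\ell$ converge weakly to an invariant probability measure $\bar\mu$. It satisfies $\bar\mu(\phi)=\int\Pi_1\phi\,dz/\int\chi$, so it is tame.

### Exponential mixing

Apply von Neumann's ergodic theorem to (12) with $\nu=\bar\mu$. It shows that the $\zeta$-eigenspace of composition with $F$ on $L^2(\bar\mu)$ is finite-dimensional for $\zeta\in Z$ and zero otherwise. Hence $\bar\mu=\sum p_i\mu_i$ has finitely many ergodic components, with $p_i>0$.

The eigenvalues of $(F,\mu_i)$ form a finite group, cyclic of some order $q_i$. The level sets of an eigenfunction for a generator split $\mu_i$ into $q_i$ cyclic components. Each is weakly mixing for $F^{q_i}$, because eigenfunctions of $F^{q_i}$ are linear combinations of eigenfunctions of $F$.

Let $q$ be a common multiple of the $q_i$, and let $\nu$ be a cyclic component of $\mu_i$. The cyclic components of all the $\mu_j$ are mutually singular, hence linearly independent. Choose a smooth $\psi$ with integral $q_i/p_i$ for $\nu$ and integral zero for all the others. Then
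$$\nu(\phi)=\lim_{K\to\infty}\frac1K\sum_{k=1}^K\bar\mu(U_\psi U^{qk-1}\phi),$$
so $\nu$ is tame.

Apply (12) to $\nu$ at the times $q_ik$. By weak mixing and von Neumann's theorem, the finite sum in (12) is the constant $\nu(\psi)\nu(\phi)$. This is exponential mixing for $\psi\in C^2$ and $\phi\in C^1$. For $C^\gamma$ observables, mollifying at scale $\varepsilon$ gives the bound $C(\varepsilon^\gamma+\tau^k\varepsilon^{-3})\|\psi\|_{C^\gamma}\|\phi\|_{C^\gamma}$. Take $\varepsilon=\tau^{k/4}$. This proves conclusion 2 for the measures $\mu_i$.

### The $\mu_i$ are the physical measures

Let $\phi\in C^2$ be real, and put $S_K\phi=\sum_{k<K}\phi\circ F^k$. Applying (11) twice to $\int U^iU_\phi U^{k-1}\phi\,dz$ gives constants $c_{\zeta\zeta'}$ such that
$$\int\phi\circ F^i\cdot\phi\circ F^{i+k}\,d\ell=\sum_{\zeta,\zeta'\in Z}c_{\zeta\zeta'}\zeta^i\zeta'^k+O(\tau^i+\tau^k).$$
Taking Cesàro limits in $i$ and then in $k$ shows that $c_{11}=\sum_j p_j\mu_j(\phi)^2$. Summing geometric series gives
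$$\int\frac{S_K\phi}K\,\frac{S_{K'}\phi}{K'}\,d\ell=c_{11}+O(1/K)\qquad(K\le K').$$
Thus $S_K\phi/K$ converges in $L^2(\ell)$, with squared error $O(1/K)$. It converges almost everywhere along the squares, and then along all integers because $\phi$ is bounded.

Using a countable dense set of functions $\phi$, we conclude that the empirical measures of $\ell$-almost every $z$ converge to an invariant measure $e_z$. Moreover
$$\int e_z\,d\ell=\bar\mu,\qquad\int e_z(\phi)^2\,d\ell=\sum_i p_i\mu_i(\phi)^2.$$
The first identity shows that almost every $e_z$ is carried by the union of the basins of the $\mu_i$. So $e_z=\sum t_i(z)\mu_i$ with $\int t_i\,d\ell=p_i$.

Choose $\phi$ so that the numbers $\mu_i(\phi)$ are distinct. The second identity says that Jensen's inequality $(\sum t_i\mu_i(\phi))^2\le\sum t_i\mu_i(\phi)^2$ is an equality almost everywhere. Hence $t_i(z)\in\{0,1\}$, and the basin of $\mu_i$ has $\ell$-measure $p_i$.

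The basins therefore cover almost all of $F(M)$. By (H2), preimages of null sets are null, so they cover almost all of $M$. This proves conclusion 1.

### Large deviations

Suppose $\mu$ is the only physical measure. By uniform approximation we may assume that $\phi\in C^2$ is real and $\mu(\phi)=0$. Use the equivalent norm $\sup_{k\ge0}\|U^k\cdot\|$, for which $\|U\|\le1$. For fixed $K$,
$$(U_{e^{t\phi}})^K=U^K+tD_K+O_K(t^2),\qquad D_K=\sum_{i<K}U^iU_\phi U^{K-1-i}.$$

By (11), $D_K-\Pi D_K\Pi$ is bounded uniformly in $K$. For $f\in C^1$, the functions $D_Kf/K=\chi\,(S_K\phi/K)\,f\circ F^K$ tend to $0$ in $L^1$, by conclusion 1. Since $E=\Pi(C^1)$ is finite-dimensional, it follows that $\|D_K\|=o(K)$.

Fix $K$ with $\|D_K\|\le\varepsilon K/4$. Then fix $t>0$ with $\|(U_{e^{t\phi}})^K\|\le e^{t\varepsilon K/2}$. Since $\mu$ is tame,
$$\mu(e^{tS_k\phi})=\mu\big((U_{e^{t\phi}})^k1\big)\le Ce^{t\varepsilon k/2}.$$
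Markov's inequality, applied to $\phi$ and $-\phi$, proves conclusion 3. ∎

## 5. Proof of Theorem A

**Lemma 6.** *Among $d\ge16$ equally spaced angles, fewer than $d/2$ have their cosine in a given closed interval of length $11.6/d$.*

*Proof.* These angles lie in two arcs $\pm[\vartheta_1,\vartheta_2]$ with $0\le\vartheta_1\le\vartheta_2\le\pi$, where
$$1-\cos(\vartheta_2-\vartheta_1)\le\cos\vartheta_1-\cos\vartheta_2\le11.6/d.$$
If $d\ge17$, then $11.6/d<1-\cos(2\pi/5)$, so each arc has length less than $2\pi/5$. The count is at most $2\lceil d/5\rceil\le2(d+4)/5<d/2$.

Let $d=16$. Each arc has length less than $\pi/2$, so it contains at most four of the angles. Suppose there are eight in total. Then $\vartheta_2-\vartheta_1\ge3\pi/8$. By symmetry assume $\vartheta_1+\vartheta_2\le\pi$, so that $\vartheta_2<3\pi/4$. Eight of the angles lie in $[-\vartheta_2,\vartheta_2]$, so $\vartheta_2\ge7\pi/16$. Consequently
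$$\cos\vartheta_1-\cos\vartheta_2\ge2\sin\tfrac{3\pi}{16}\,\sin\big(\vartheta_2-\tfrac{3\pi}{16}\big)\ge\sqrt2\sin\tfrac{3\pi}{16}>0.78>\tfrac{11.6}{16},$$
a contradiction. ∎

We now verify (H1)–(H3) with $\kappa=1.4\cdot2\pi|\alpha|/d$ and $\Lambda=d-\frac12$.

For $|t|\le\kappa$, the vector $DF_{a,\alpha}(\theta,x)(1,t)$ has first component $d$ and slope
$$\frac{2\pi\alpha\cos2\pi\theta-2xt}d=\frac{2\pi\alpha}d(\cos2\pi\theta+e),\qquad|e|\le\frac{5.6}d.$$
For nearby $F$, the slope has the form on the right with $|e|\le5.7/d$. Since $1+5.7/16<1.4$, (H1) holds.

Fix $z=(z_1,z_2)$. The set $\{F_1=z_1\}$ consists of $d$ graphs $\theta=\gamma_i(x)$. They are $C^2$-close to the constants $(z_1+i)/d$, uniformly in $z$. The function $x\mapsto F_2(\gamma_i(x),x)$ has second derivative close to $-2$, so each graph contains at most two preimages of $z$. Also, $\det DF$ is $C^1$-close to $-2dx$, so it vanishes at most once on each vertical segment. This proves (H2).

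Finally, let $v$ have slope $2\pi\alpha u/d$. Suppose $v\in DF(y)\mathcal C_\kappa$ for a preimage $y$ on the $i$th graph. If $F$ is close enough to $F_{a,\alpha}$, then
$$|u-\cos(2\pi(z_1+i)/d)|\le5.8/d.$$
By Lemma 6, fewer than $d/2$ graphs qualify. So (H3) holds with $m=d-1<\Lambda$, and Theorem C applies. ∎

## 6. Proof of Theorem B

Let $F=F_{a_0,\alpha}$ with $\alpha>0$ small, in the original coordinates. We use three known facts.

- The basin of $\mu$ has full area. Its density is bounded below on some nonempty open set $O$, because $\mu$ is obtained from a full-branch induced map with bounded distortion on a set with nonempty interior [AV, ALP, G].
- The parameter $a_0$ is a limit of parameters $a'$ for which $0$ is periodic under $x\mapsto a'-x^2$. This follows, for example, from density of hyperbolicity [GS, Ly]: $a_0$ lies in the closure of no hyperbolic window, and each window contains such an $a'$. The basin of the resulting superattracting cycle is dense among real points with bounded orbit.
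- If $|Z^{(l)}|\ge c$ on an interval, with $l\ge1$, then the subset where $|Z|<\eta$ has length at most $C_l(\eta/c)^{1/l}$ [CCW].

We construct a set $S$ of measure at least $e^{-C\sqrt n}$ which is so thin that few other points share its image under $F^n$.

### Step 1: images of horizontal lines

For $X:\mathbb R\to I$ put
$$\mathcal TX(\theta)=a_0+\alpha\sin\omega\theta-X(\theta/d)^2,\qquad\omega=2\pi/d.$$
The map $F$ sends the graph of $X$ to the graph of $\mathcal TX$, both projected to $M$. For small $\alpha$, every $X=\mathcal T^k(\text{constant})$ with $k\ge1$ satisfies
$$|X^{(l)}(\theta)-\alpha\omega^l\sin^{(l)}(\omega\theta)|\le9\alpha\omega^ld^{-l}\qquad(1\le l\le5). \tag{13}$$
Indeed, constants and functions satisfying (13) have $|X^{(l)}|\le2\alpha\omega^l$. Hence $(X^2)^{(l)}=2XX^{(l)}+O(\alpha^2)$ has modulus at most $9\alpha\omega^l$, which gives (13) for $\mathcal TX$.

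Let $\mathcal A$ be the set of these functions with $k\ge2$.

**Lemma 7.** *Let $X,Y\in\mathcal A$, $\epsilon=\pm1$ and $t\in d^{-1}\mathbb Z$, with $t\notin\mathbb Z$ if $\epsilon=1$. Put $Z(\theta)=X(\theta)-\epsilon Y(\theta+t)$. In any unit interval, the set $\{|Z|<\eta\}$ has length at most $C\eta^{1/4}$, where $C$ depends only on $F$.*

*Proof.* It suffices to show that $\max(|Z|,|Z^{(3)}|,|Z^{(4)}|)\ge c>0$ everywhere. Indeed, $Z$ is bounded in $C^5$. So a unit interval then splits into boundedly many intervals on each of which one of these three quantities is at least $c/2$, and the sublevel estimate applies.

Suppose first that $A=1-\epsilon e^{i\omega t}\ne0$. Since $\epsilon e^{i\omega t}$ is a $2d^2$-th root of unity, $|A|\ge3d^{-2}$. By (13), for $l=3,4$,
$$\big|Z^{(l)}(\theta)/(\alpha\omega^l)-\operatorname{Im}(i^le^{i\omega\theta}A)\big|\le18d^{-3}.$$
One of the two imaginary parts has modulus at least $|A|/\sqrt2\ge2d^{-2}>18d^{-3}$, as required.

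Now suppose $A=0$. Then $\epsilon=-1$, the number $t'=t/d$ lies in $\frac12+\mathbb Z$, and $d$ is even. Write $X=\mathcal TX_1$ and $Y=\mathcal TY_1$. The sine terms cancel, leaving
$$Z(d\theta)=2a_0-x^2-y^2,\qquad x=X_1(\theta),\quad y=Y_1(\theta+t').$$
By (13), for $l=3,4$ and small $\alpha$, the $l$th derivative of this function is
$$-2\alpha\omega^l\big(\operatorname{Im}(i^le^{i\omega\theta}A')+e_l\big),\qquad A'=x+ye^{i\omega t'},\quad|e_l|\le37d^{-3}.$$
Where $|Z(d\theta)|\le1$, we have $x^2+y^2\ge1$. Since $2t'$ is odd and $d$ is even, $|\sin\omega t'|\ge\sin(\pi/d)\ge2/d$. Therefore $|A'|\ge\max(|x|,|y|)\,|\sin\omega t'|\ge\sqrt2/d$. One of the two imaginary parts has modulus at least $1/d>37d^{-3}$. ∎

Two points have the same image under $F$ exactly when they are related by one of the $2d$ symmetries $\iota(\theta,x)=(\theta+j/d,\epsilon x)$. An *$\eta$-strip* is the projection to $M$ of a set
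$$\{(\theta,x):\theta\in J,\ |x-Y(\theta)|<\eta\},$$
where $Y\in\mathcal A$ and $J$ is an open interval of length $2$. We claim that every $\eta$-strip $\Sigma$ satisfies
$$\mu(\iota\Sigma)\le C\eta^{1/4}\qquad(\iota\ne\mathrm{id}). \tag{14}$$

Let $X\in\mathcal A$, and let $\theta$ range over a unit interval. If $(\theta,X(\theta))\in\iota\Sigma$, then $|X(\theta)-\epsilon Y(\theta+t)|<\eta$ for one of at most three values $t\in-j/d+\mathbb Z$. By Lemma 7, such $\theta$ have measure at most $C\eta^{1/4}$.

For $k\ge2$, the image under $F^k$ of normalized area is an average of the measures $d\theta$ on such unit graphs. The Cesàro averages of these images converge weakly to $\mu$. The strips are open, so (14) follows.

### Step 2: a thin set of large measure

The points $\pm1/(d-1)$ are fixed by $\theta\mapsto d\theta$, and $\sin2\pi\theta$ has opposite signs at them. So there are arbitrarily small $\alpha>0$ for which $F$ acts on one of these two invariant fibres as $x\mapsto a'-x^2$ with $0$ periodic. Fix such an $\alpha$, and call the cycle $\Gamma$.

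The preimages of this fibre are dense in $M$, and each iterate of $F$ acts on each fibre as a nonconstant polynomial. Hence $O$ contains a point $y_0$ whose orbit enters the invariant fibre and converges to $\Gamma$. The convergence is faster than any exponential.

Let $L\ge d$ be a Lipschitz constant for $F$. For large $p$, let $B\subset O$ be the closed square of side $(2L)^{-p}$ centred at $y_0$, and put $S=F^p(B)$. By invariance,
$$\mu(S)\ge\mu(B)\ge e^{-Cp}. \tag{15}$$

For $p/2\le k\le p$, the set $F^kB$ lies within $2^{1-p}$ of the corresponding point of $\Gamma$. At a fixed proportion of these times, that point has $x=0$. The vertical derivative of $F$ is $-2x$, so the vertical derivative of $F^p$ on $B$ has modulus at most $4^p(2^{1-p})^{c'p}\le e^{-cp^2}$.

Compare $F^kS$ with the image under $F^{p+k}$ of the horizontal midline of $B$. That image is a graph from $\mathcal A$ over an interval of length at most $d^k$. Hence
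$$F^kS\ \text{ is covered by at most $d^k$ $\eta$-strips, with }\ \eta=4^ke^{-cp^2}. \tag{16}$$

### Step 3: the correlation

Put $A_n=F^nS$, so that $S\subset F^{-n}A_n$. Let $y'\in F^{-n}A_n\setminus S$, and choose $y\in S$ with $F^ny=F^ny'$. At the last time $k<n$ with $F^ky\ne F^ky'$, we have $F^ky'\in\iota(F^kS)$ for some $\iota\ne\mathrm{id}$. By invariance, (14) and (16),
$$\mu(F^{-n}A_n\setminus S)\le C\sum_{k<n}d^k\big(4^ke^{-cp^2}\big)^{1/4}\le C(2d)^ne^{-cp^2/4}.$$
Take $p=\lceil C_1\sqrt n\rceil$, with $C_1$ so large that the right side is at most $e^{-n}$ for large $n$.

The cyclic components of $\mu$ are mutually singular and have no atoms. So they are linearly independent on smooth functions vanishing near $\Gamma$. We can therefore choose a smooth $\psi$ that equals $1$ near $\Gamma$ and has mean zero for each of them. For large $n$ we have $\psi=1$ on $S$, and (15) gives
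$$\int\psi\cdot\mathbf 1_{A_n}\circ F^n\,d\mu\ge\mu(S)-\|\psi\|_\infty e^{-n}\ge e^{-C\sqrt n}.\qquad∎$$

## References

[A] J. F. Alves, *SRB measures for non-hyperbolic systems with multidimensional expansion*, Ann. Sci. École Norm. Sup. 33 (2000).

[AB] J. F. Alves, W. Bahsoun, *Decay of correlations for partially hyperbolic skew-products*, arXiv:2607.21516.

[AF] R. Aimino, J. M. Freitas, *Large deviations for dynamical systems with stretched exponential decay of correlations*, arXiv:1812.09742.

[AFLV] J. F. Alves, J. M. Freitas, S. Luzzatto, S. Vaienti, *From rates of mixing to recurrence times via large deviations*, Adv. Math. 228 (2011).

[ALP] J. F. Alves, S. Luzzatto, V. Pinheiro, *Markov structures and decay of correlations for non-uniformly expanding dynamical systems*, Ann. Inst. H. Poincaré Anal. Non Linéaire 22 (2005).

[AV] J. F. Alves, M. Viana, *Statistical stability for robust classes of maps with non-uniform expansion*, Ergodic Theory Dynam. Systems 22 (2002).

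[BG] V. Baladi, S. Gouëzel, *A note on stretched exponential decay of correlations for the Viana–Alves map*, arXiv:math/0311189.

[BST] J. Buzzi, O. Sester, M. Tsujii, *Weakly expanding skew-products of quadratic maps*, Ergodic Theory Dynam. Systems 23 (2003).

[BT] V. Baladi, M. Tsujii, *Anisotropic Hölder and Sobolev spaces for hyperbolic diffeomorphisms*, Ann. Inst. Fourier 57 (2007).

[CCW] A. Carbery, M. Christ, J. Wright, *Multidimensional van der Corput and sublevel set estimates*, J. Amer. Math. Soc. 12 (1999).

[CL] R. Castorrini, C. Liverani, *Quantitative statistical properties of two-dimensional partially hyperbolic systems*, Adv. Math. 409 (2022).

[DHL] K. Díaz-Ordaz, M. P. Holland, S. Luzzatto, *Statistical properties of one-dimensional maps with critical points and singularities*, arXiv:0709.1723.

[DL] A. Delplanque, H. Li, *Strong positive recurrence for strongly entropy expanding maps*, arXiv:2610.29814.

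[G] S. Gouëzel, *Decay of correlations for nonuniformly expanding systems*, Bull. Soc. Math. France 134 (2006).

[GS] J. Graczyk, G. Świątek, *Generic hyperbolicity in the logistic family*, Ann. of Math. 146 (1997).

[Lu] S. Luzzatto, *Mixing and decay of correlations in non-uniformly expanding maps: a survey of recent results*, arXiv:math/0301319.

[Ly] M. Lyubich, *Dynamics of quadratic polynomials, I–II*, Acta Math. 178 (1997).

[T1] M. Tsujii, *Physical measures for partially hyperbolic surface endomorphisms*, Acta Math. 194 (2005).

[T2] M. Tsujii, *Decay of correlations in suspension semi-flows of angle-multiplying maps*, Ergodic Theory Dynam. Systems 28 (2008).

[V] M. Viana, *Multidimensional nonhyperbolic attractors*, Publ. Math. IHÉS 85 (1997).

[Y] L.-S. Young, *Recurrence times and rates of mixing*, Israel J. Math. 110 (1999).
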